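\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Brnr}{\operatorname{Br}_{\mathrm{nr}}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\bs}{\backslash}

\title{Weak approximation and Hasse principle for homogeneous spaces with finite stabilizer of type $\GL_2$}
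\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a finite group with a representation $G\to\GL_2(\F_p)$ whose kernel is solvable and whose image contains $\SL_2(\F_p)$. Over every sufficiently large number field, we prove that the Brauer--Manin obstruction is the only obstruction to the Hasse principle and to weak approximation, at all places, for $G\bs\SL_n$ and for a class of its twisted forms. This gives a Grunwald--Wang theorem for $\GL_2(\Z/N\Z)$ over such fields, with wild ramification allowed. We also show that every finite group is a quotient, with abelian kernel, of a group whose tame Grunwald problems are all solvable over every sufficiently large number field.

\noindent{\bf Keywords:} homogeneous space, weak approximation, Hasse principle, Grunwald problem.

\noindent{\bf MSC classes (2020):} 14G12, 14M17, 11R32, 12F12.
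\end{abstract}

\section{Introduction}

Let $K$ be a number field. A smooth geometrically integral $K$-variety $X$ has \emph{property} (BM) if $X(K)$ is dense in the set of points of $\prod_vX(K_v)$ orthogonal to the unramified Brauer group $\Brnr X$. The Brauer--Manin obstruction then accounts for every failure of the Hasse principle and of weak approximation on $X$. A conjecture of Colliot-Th\'el\`ene \cite{CT03} predicts this property for all homogeneous spaces of connected linear groups. Borovoi \cite{Bor96} proved it for connected stabilizers, and the general case reduces to homogeneous spaces of $\SL_n$ with finite stabilizer (cf.\ \cite{DLA19}). That case contains the inverse Galois problem.

For solvable stabilizers the question now has an answer. Neukirch \cite{Neu79} treated constant groups of order prime to the number of roots of unity in $K$, and Lucchini Arteche \cite{LA14} extended this to non-constant groups and to the Hasse principle. After work of Harari \cite{Har07} and of Harpaz and Wittenberg \cite{HW20}, Demeio \cite{Dem26} proved (BM) for all finite solvable stabilizers. Much less is known for non-solvable groups. The examples come from positive answers to Noether's problem, as for symmetric groups (for alternating groups see \cite{Sca26} and \cite{Alt26}), and from the group extensions studied by Boughattas and Neftin \cite{BN24}.

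In this text we prove the conjecture, over all sufficiently large number fields, for a class of stabilizers involving every simple group $\PSL_2(\F_p)$. The main examples are the following. Grunwald problems are recalled below.

\begin{thm}[Consequence of Theorem \ref{main}]\label{intro}
Let $N\geq1$, let $G$ be $\GL_2(\Z/N\Z)$ or $\SL_2(\Z/N\Z)$, and let $X=G\bs\SL_n$.
\begin{itemize}
\item[(i)] There is a number field $K_0$ such that $X$ has property \textup{(BM)} over every number field $K\supset K_0$. If $N$ is prime, then $X$ satisfies weak approximation over these fields, and every Grunwald problem for $G$ has a solution.
\item[(ii)] If $K$ contains the roots of unity of order $|G|^2$, then every Grunwald problem for $G$ at places not dividing $|G|$ has a solution.
\end{itemize}
\end{thm}

This is an analogue for $\GL_2$ of the Grunwald--Wang theorem. To our knowledge, (BM) was not previously known over large number fields for stabilizers involving infinitely many simple groups of Lie type. Theorem \ref{main} allows an arbitrary solvable group in place of the congruence kernel, and it does not assume that $X$ has a rational point. Away from the wild places the method handles arbitrary composition factors.

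\begin{thm}[Consequence of Theorem \ref{general}]\label{intro2}
Every finite group is the quotient of a finite group $G$ by an abelian normal subgroup, where $G$ has the following property. There is a number field $K_0$ such that, over every number field $K\supset K_0$, every Grunwald problem for $G$ at places not dividing $|G|$ has a solution.
\end{thm}

For these groups and fields, this answers the tame approximation question of Demarche, Lucchini Arteche and Neftin \cite{DLN17}. Our results fall short of the full conjecture in two ways. The base field has to be large, and the group $\PSL_2(\F_p)$ itself is not covered. Note also that they rely on Demeio's theorem, which we quote from a preprint.\\

A \emph{Grunwald problem} for a finite group $G$ consists of a finite set $S$ of places and of homomorphisms $\varphi_v:\Gamma_{K_v}\to G$ for $v\in S$. A \emph{solution} is a surjection $\Gamma_K\to G$ whose restriction to each $\Gamma_{K_v}$ is conjugate to $\varphi_v$. Approximation on $G\bs\SL_n$ at the places of $S$ is equivalent to the surjectivity of
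\[H^1(K,G)\to\prod_{v\in S}H^1(K_v,G)\]
(cf.\ \cite{Har07}, \cite{LA14}). To force the global homomorphism to be onto, one adds unramified conditions at auxiliary places, one for each conjugacy class, since no proper subgroup meets all conjugacy classes. We will do this without further mention.

A classical way to solve Grunwald problems is to specialize a $G$-cover of the projective line. D\`ebes and Ghazi \cite{DG12} did this for unramified problems, and K\"onig, Legrand and Neftin \cite{KLN19} described the ramified specializations at large places. They showed that no single cover suffices once $G$ has a non-cyclic abelian subgroup (see also \cite{KN21}).

We apply this method only to a quotient $H$ of $G$ with solvable kernel, and leave the kernel to Demeio's theorem and the fibration method. Two new ingredients are then needed. The first is that the resulting fibration has no more unramified Brauer classes than $X$. We prove this in section \ref{prelim}, under a condition on $H^3(H,\Q/\Z)$. The second is a single $H$-cover whose fibres contain the projectivizations of all two-dimensional local representations, at all places of all finite extensions of its field of definition. We construct it in section \ref{GL2}, where the main theorem is proved. Section \ref{arbitrary} deals with arbitrary composition factors.

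\paragraph*{Notation}
All fields have characteristic $0$, and $K$ is a number field. We write $\Gamma_F$ for the absolute Galois group of a field $F$, and $\bar V$ for the base change of a $K$-variety $V$ to $\bar K$. Homomorphisms of profinite groups are continuous. Over $\bar K$ we identify the roots of unity with $\Q/\Z$. If $Y$ is a smooth curve, $Y^c$ is its smooth compactification, and the points of $Y^c\smallsetminus Y$ are its \emph{boundary points}.

Unramified Brauer classes pull back to unramified classes under any morphism of smooth varieties. Among varieties with a rationally connected smooth compactification, (BM) is a stable birational invariant and passes to products. The stable birational class of $G\bs\SL_n$ depends only on $G$, and that attached to $G_1\times G_2$ is the product of those attached to $G_1$ and $G_2$.

If $X$ is a homogeneous space of $\SL_n$ over $K$ with finite geometric stabilizer $G$, its \'etale fundamental group $E$ is an extension
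\[1\to G\to E\to\Gamma_K\to1.\]
For a field $F\supset K$, a point $x\in X(F)$ defines a lift $s_x:\Gamma_F\to E$ of $\Gamma_F\to\Gamma_K$, up to conjugation by $G$. Every lift arises in this way, because it defines an $F$-form of the cover $\SL_n\to\bar X$, which is a torsor under $\SL_n$ and so has a point. We write $E_0$ for the centralizer of $G$ in $E$. We call $X$ \emph{inner} if $E=GE_0$, that is, if the outer action of $\Gamma_K$ on $G$ is trivial.

\section{Preliminaries}\label{prelim}

We use two arithmetic results. Recall that a scheme over a field is \emph{split} if it has a geometrically integral open subscheme.

\begin{thm}[Demeio {\cite[Theorem 1.1]{Dem26}}]\label{demeio}
Over a number field, every homogeneous space of $\SL_n$ with finite solvable geometric stabilizer has property \textup{(BM)}.
\end{thm}

\begin{thm}[Harari \cite{Har94}; see {\cite[Theorem 1.3(i)]{HWW22}} for this form]\label{harari}
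Let $V$ be a smooth proper irreducible $K$-variety and $V\to\PP^1_K$ a dominant morphism with rationally connected geometric generic fibre. Suppose that all fibres are split and that the fibres above all but finitely many $K$-points have property \textup{(BM)}. Then $V$ has property \textup{(BM)}.
\end{thm}

\begin{defi}
Let $H$ be a finite group. A \emph{good $H$-cover} over $K$ is an $H$-torsor $Y\to U$, with $U$ an affine open subset of $\PP^1_K$, such that
\begin{itemize}
\item $Y$ is geometrically connected and its boundary points are $K$-rational;
\item every cyclic subgroup of $H$ fixes a boundary point.
\end{itemize}
For a field $F\supset K$, a homomorphism $\Gamma_F\to H$ is a \emph{specialization} of an $H$-torsor $Y\to U$ if the torsor it defines is isomorphic to the fibre of $Y$ at a point of $U(F)$.
\end{defi}

For a good cover, the decomposition group of a boundary point equals its inertia group, and so is cyclic. The next lemma is an instance of the twisting argument of \cite{DG12}.

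\begin{lem}\label{cyclic}
Let $Y\to U$ be a good $H$-cover and $v$ any place of $K$. Every homomorphism $\varphi:\Gamma_{K_v}\to H$ with cyclic image is a specialization of $Y$.
\end{lem}

\begin{proof}
A boundary point fixed by the image of $\varphi$ gives a $K_v$-point of the twist of $Y^c$ by $\varphi$. This twist is smooth, so it has infinitely many $K_v$-points. One of them lies above a point $u\in U(K_v)$, and the fibre $Y_u$ is then the torsor defined by $\varphi$.
\end{proof}

For the rest of this section we fix the following data:
\begin{itemize}
\item an inner homogeneous space $X$ of $\SL_n$ over $K$, with geometric stabilizer $G$ of order $m>1$, such that $\mu_{m^2}\subset K$;
\item a surjection $h:E\to H$, trivial on $E_0$, such that $R:=G\cap\ker h$ is solvable;
\item a good $H$-cover $Y\to U$.
\end{itemize}
Thus $H=G/R$. Let $X'\to X$ be the $H$-torsor defined by $h$, and $X_0\to X$ the finite \'etale cover defined by the subgroup $E_0$. Both $X'$ and $X_0$ are geometrically integral. Put
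\[W:=H\bs(X'\times Y),\qquad q:W\to X,\qquad f:W\to U.\]
A pair $(x,u)\in X(F)\times U(F)$ lifts to $W(F)$ if and only if the torsors $X'_x$ and $Y_u$ are isomorphic. The fibres of $f$ are twists of $X'$. The action of the simply connected group $\SL_n$ lifts to them, and makes them homogeneous spaces with geometric stabilizer $R$. Finally $\bar W=G\bs(\SL_n\times\bar Y)$.

\begin{pro}\label{fibration}
Let $W^c\to\PP^1_K$ extend $f$ to a smooth projective compactification of $W$. All its fibres are split, and $W$ has property \textup{(BM)}.
\end{pro}

\begin{proof}
The fibres above $U$ are split. Let $t$ be a local parameter at a point outside $U$. This point is $K$-rational, and over $K((t))$ the torsor $Y$ is given by a homomorphism to a cyclic group $\langle h(g)\rangle$ with $g\in G$. By Kummer theory this homomorphism lifts to $\psi:\Gamma_{K((t))}\to\langle g\rangle$.

Let $\kappa=K(X_0)$. The generic point of $X_0$ gives a lift $s:\Gamma_\kappa\to E_0$. Since $E_0$ centralizes $g$, the map $\sigma\mapsto\psi(\sigma)s(\sigma)$ is a homomorphism $\Gamma_{\kappa((t))}\to E$. It comes from a point of $X$ at which $X'$ is the torsor defined by $h\circ\psi$. Hence $W$ has a $\kappa((t))$-point above the natural $\kappa((t))$-point of $U$, and it extends to a $\kappa[[t]]$-point of $W^c$. As $W^c$ is regular and $t$ has valuation $1$, its closed point is a smooth $\kappa$-point of the fibre $t=0$. Since $K$ is algebraically closed in $\kappa$, this fibre is split. Theorems \ref{demeio} and \ref{harari} now apply.
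\end{proof}

\begin{lem}\label{abelian}
Let $F\supset K$ be a field and $A\subset\SL_n(F)$ a finite abelian group of order dividing $m$. Then $A\bs\SL_n$ is stably rational over $F$. If $A$ acts on $Y_F$ through a homomorphism $A\to H$ with image $C$, then pull-back is an isomorphism
\[\Br(C\bs Y^c_F)\xrightarrow{\ \sim\ }\Brnr\bigl(A\bs(\SL_n\times Y_F)\bigr).\]
\end{lem}

\begin{proof}
Embed $A$ in a split torus $D$. The variety $A\bs(\SL_n\times Y_F\times D)$ is a $D$-torsor over $A\bs(\SL_n\times Y_F)$ and an $\SL_n$-torsor over $A\bs(Y_F\times D)$. The latter is a torsor over $C\bs Y_F$ under the split torus $D/\ker(A\to H)$. All these torsors are generically trivial, which gives the second assertion. The same argument without $Y$ gives the first.
\end{proof}

To pass from $W$ to $X$ we have to compare their Brauer groups. The use of abelian subgroups for this purpose goes back to Bogomolov \cite{Bog87}.

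\begin{pro}\label{brauer}
Suppose that
\begin{itemize}
\item[(a)] every abelian subgroup of $G$ has cyclic image in $H$;
\item[(b)] a class in $H^3(H,\Q/\Z)$ that vanishes on all cyclic subgroups is zero.
\end{itemize}
Then $q^*:\Brnr X\to\Brnr W$ is surjective.
\end{pro}

\begin{proof}
Let $\alpha\in\Brnr W$, with image $\bar\alpha\in\Br\bar W$. We proceed in three steps.

\paragraph*{Step 1: The geometric class}
We show that $\bar\alpha$ comes from a class $b\in H^2(G,\Q/\Z)$ that vanishes on all abelian subgroups.

Put $T=\SL_n\times\bar Y$, and $W_A=A\bs T$ for a subgroup $A\subset G$. Since $\bar Y$ is an affine curve, the group $\Pic T=\Pic\bar Y$ is divisible. Multiplication by $|A|$ on $\Pic W_A$ factors through it, so $\Pic W_A\otimes\Q/\Z=0$. Therefore $\Br W_A=H^2(W_A,\Q/\Z)$. By the K\"unneth formula, $H^2(T,\Q/\Z)=0$ and $H^1(T,\Q/\Z)$ is the $H$-module $M:=H^1(\bar Y,\Q/\Z)$. The Hochschild--Serre spectral sequence gives exact sequences, compatible with restriction,
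\begin{equation}\label{HS}
M^A\to H^2(A,\Q/\Z)\to\Br W_A\to H^1(A,M).
\end{equation}
If $A$ is abelian, then $\bar\alpha$ vanishes on $W_A$, by Lemma \ref{abelian} and Tsen's theorem.

The image $c\in H^1(G,M)$ of $\bar\alpha$ therefore vanishes on cyclic subgroups. Its restriction to $R$ is a homomorphism, hence is zero, and $c$ is inflated from a class $c'\in H^1(H,M)$. Inflation is injective in degree $1$, so $c'$ vanishes on the cyclic subgroups of $H$. Now the spectral sequence of $\bar Y\to\bar U$ has a differential
\[H^1(H,M)\to H^3(H,\Q/\Z),\]
which commutes with restriction to subgroups and is injective because $H^2(\bar U,\Q/\Z)=0$. By (b) we get $c'=0$. So $\bar\alpha$ comes from some $b\in H^2(G,\Q/\Z)$.

If $A$ is abelian, then $b|_A$ lies in the image of the first map of \eqref{HS}. By functoriality for $T\to\bar Y$, this map factors through $H^2(h(A),\Q/\Z)$, which is zero by (a). Hence $b|_A=0$.

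\paragraph*{Step 2: Construction of an unramified class on $X$}
The class $b$ is killed by $m$, so it comes from a central extension $\tilde G$ of $G$ by $\mu_m$. By Step 1, commuting elements of $G$ have commuting lifts. In particular the preimage $\tilde Z$ of the centre $Z$ of $G$ is central in $\tilde G$.

The group $E_0$ is a central extension of $\Gamma_K$ by $Z$. The field $K$ is totally imaginary, so $H^3(K,\mu_m)=0$, and $E_0$ lifts to a central extension $\tilde E_0$ of $\Gamma_K$ by $\tilde Z$. The quotient $\tilde E$ of $\tilde G\times\tilde E_0$ by the antidiagonal copy of $\tilde Z$ is a central extension of $E=GE_0$ by $\mu_m$. It defines a class in $H^2(X,\mu_m)$, whose image $\beta\in\Br X$ is such that $\alpha-q^*\beta$ vanishes on $\bar W$.

We check that $\beta$ is unramified. Let $\kappa((t))$ be the completion of $K(X)$ at a discrete valuation trivial on $K$, and let $\varphi:\Gamma_{\kappa((t))}\to E$ be the corresponding homomorphism. Let $\chi:\Gamma_{\kappa((t))}\to\Z/m^2\Z$ be the Kummer character of $t$. On inertia we have $\varphi=g^\chi$ for some $g\in G$, and $g$ centralizes the image of $\varphi$ because $\mu_m\subset\kappa$. Thus $\psi:=g^{-\chi}\varphi$ is an unramified homomorphism with values in $C_G(g)E_0$. A lift $\tilde g\in\tilde G$ of $g$ centralizes the preimage of this group in $\tilde E$, and $\tilde g^{m^2}=1$. Multiplication by $\tilde g^\chi$ is therefore an isomorphism of extensions $\psi^*\tilde E\simeq\varphi^*\tilde E$. So the class $\varphi^*\tilde E$ is inflated from $\Gamma_\kappa$, and the residue of $\beta$ is zero.

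\paragraph*{Step 3: The algebraic classes}
After subtracting $q^*\beta$ we may assume that $\bar\alpha=0$. We show that $\alpha$ is then constant.

Let $F=K(X_0\times Y)$, so that $\Gamma_F\to\Gamma_K$ is surjective. The fibre of $f$ at the natural $F$-point of $U$ is $X'_F$. The generic point of $X_0$ identifies it with $R\bs\SL_{n,F}$, with $R$ constant. The restriction map
\[\Pic\bar W\to\Pic(R\bs\SL_{n,\bar F})=\Hom(R,\mu_m)\]
is injective, because $\Pic\bar U=0$ and the geometric fibres of $f$ are integral and have no non-constant units. Hence $\Gamma_K$ acts trivially on $\Pic\bar W$, and the image of $\alpha$ in $H^1(K,\Pic\bar W)$ is determined by the induced homomorphism $a:\Gamma_F\to\Hom(R,\mu_m)$. For $r\in R$, the class $\alpha$ becomes constant on the stably rational variety $\langle r\rangle\bs\SL_{n,F}$. So $a(\sigma)(r)=1$ for all $\sigma$ and $r$, and $a$ is trivial.

It follows that $\alpha$ comes from $H^2(K,\bar K[W]^*)=H^2(K,\bar K[U]^*)$. Thus $\alpha=f^*\gamma$ with $\gamma\in\Br U$. Since $\alpha$ is unramified and the fibres of $W^c\to\PP^1_K$ are split, the residues of $\gamma$ vanish. Therefore $\gamma\in\Br\PP^1_K=\Br K$.
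\end{proof}

\begin{cor}\label{criterion}
Assume \textup{(a)} and \textup{(b)}. Let $(x_v)\in\prod_vX(K_v)$ be orthogonal to $\Brnr X$. If $h\circ s_{x_v}$ is a specialization of $Y$ for every $v$, then $(x_v)$ lies in the closure of $X(K)$.
\end{cor}

\begin{proof}
Each $x_v$ lifts to a point $w_v\in W(K_v)$. The family $(w_v)$ is orthogonal to $\Brnr W$ by Proposition \ref{brauer}, so it lies in the closure of $W(K)$ by Proposition \ref{fibration}.
\end{proof}

\section{Weak approximation and Hasse principle for stabilizers of type $\GL_2$}\label{GL2}

In this section $p\geq5$ is a prime and $e:=p(p^2-1)$. The order of every element of $\GL_2(\F_p)$ divides $e$.

\begin{defi}
A homogeneous space $X$ of $\SL_n$ with finite geometric stabilizer $G$ is \emph{of type $\GL_2(\F_p)$} if it is inner and there is a homomorphism $\rho:E\to\GL_2(\F_p)$ such that $\rho(G)\supset\SL_2(\F_p)$ and $G\cap\ker\rho$ is solvable.
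\end{defi}

For $X=G\bs\SL_n$ with $G$ constant we have $E=G\times\Gamma_K$, so this is a condition on $G$ alone. Twisting the extension $E$ by a class in $H^2(K,Z(G)\cap\ker\rho)$ gives further examples. Here is our main result.

\begin{thm}\label{main}
There is a number field $K_{(p)}$, depending only on $p$, with the following property. Let $X$ be a homogeneous space of type $\GL_2(\F_p)$, with geometric stabilizer $G$, over a number field $K$ containing $\mu_{|G|^2}$.
\begin{itemize}
\item[(i)] If $K\supset K_{(p)}$, then $X$ has property \textup{(BM)}.
\item[(ii)] Without this assumption, a point $(x_v)$ orthogonal to $\Brnr X$ lies in the closure of $X(K)$ whenever $\rho\circ s_{x_v}$ has cyclic image in $\PGL_2(\F_p)$ for all $v$ dividing $e$.
\end{itemize}
\end{thm}

We first verify the hypotheses of Proposition \ref{brauer} and construct the two covers that we need. From now on $H$ is $\PSL_2(\F_p)$ or $\PGL_2(\F_p)$.

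\begin{lem}\label{groups}
Every abelian subgroup of $\GL_2(\F_p)$ has cyclic image in $\PGL_2(\F_p)$. In particular, if $\mu_e\subset K$ and $v\nmid e$, every homomorphism $\Gamma_{K_v}\to\GL_2(\F_p)$ has cyclic projective image. Moreover $H$ satisfies condition \textup{(b)}.
\end{lem}

\begin{proof}
The centralizer of a non-scalar matrix $g$ is $\F_p[g]^*$, and $\F_p[g]^*/\F_p^*$ is cyclic of order $p-1$, $p$ or $p+1$. This proves the first assertion. For the second, the archimedean places are complex, and at a finite place $v\nmid e$ the homomorphism is tame. Its image is abelian because $\mu_e\subset K_v$.

The Sylow subgroups of $H$ are cyclic or dihedral, the Klein group being counted as dihedral. By duality it suffices to show that, for a dihedral group $D$, the group $H_3(D,\Z)$ is generated by classes coming from cyclic subgroups. Let $D$ act on the sphere $S^2$ by rotations, and let $\Sigma$ be the finite set of points with non-trivial stabilizer. These stabilizers $D_x$ are cyclic. In equivariant homology we have $H_3^D(S^2,\Sigma)=H_3(D\bs S^2,D\bs\Sigma)=0$, so the map
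\[\bigoplus_{x\in D\bs\Sigma}H_3(D_x,\Z)=H_3^D(\Sigma)\to H_3^D(S^2)\]
is onto. The Gysin sequence $H_3^D(S^2)\to H_3(D,\Z)\to H_0(D,\Z)$ is exact, and its second map is zero because $H_3(D,\Z)$ is finite. This proves the claim.
\end{proof}

The first cover is the hypergeometric one. We recall its construction by Belyi's rigidity argument \cite{Bel79}, using Levelt's companion matrices (cf.\ \cite{BH89}).

\begin{lem}\label{rigid}
If $\mu_e\subset K$, there is a good $H$-cover over $K$.
\end{lem}

\begin{proof}
Let $\lambda$ generate $\F_{p^2}^*$ and put $\delta=\lambda^{p+1}$. Let $A,B\in\GL_2(\F_p)$ be the companion matrices with eigenvalues
\[\begin{array}{lll}
\{1,\delta\}\ \text{ and }\ \{\lambda,\lambda^p\}&\text{if}&H=\PGL_2(\F_p),\\[1mm]
\{\delta,\delta^{-1}\}\ \text{ and }\ \{\lambda^{p-1},\lambda^{1-p}\}&\text{if}&H=\PSL_2(\F_p).
\end{array}\]
They have the same determinant and $A-B$ has rank $1$, so $AB^{-1}$ is a transvection. As $B$ has no eigenvector over $\F_p$, the group $L=\langle A,B\rangle$ contains $\SL_2(\F_p)$. Its projective image is $H$. Each $g\in\{A,AB^{-1},B\}$ generates $H\cap(\F_p[g]^*/\F_p^*)$, and every cyclic subgroup of $H$ is conjugate in $H$ to a subgroup of one of these three groups.

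Let $U=\PP^1_K\smallsetminus\{0,1,\infty\}$, and let $\gamma_0,\gamma_1,\gamma_\infty$ be the usual generators of $\pi_1(\bar U)$, with product $1$. Sending them to $A^{-1}$, $AB^{-1}$, $B$ defines $\theta:\pi_1(\bar U)\to L$. Split $\pi_1(U)\to\Gamma_K$ by a section normalizing the inertia group generated by $\gamma_1$. For $\sigma\in\Gamma_K$ put $\theta^\sigma(\gamma)=\theta(\sigma\gamma\sigma^{-1})$. Since $\mu_e\subset K$, each $\theta^\sigma(\gamma_i)$ is conjugate to $\theta(\gamma_i)$, and $\theta^\sigma(\gamma_1)=\theta(\gamma_1)$.

The traces and determinants of two $2\times2$ matrices and of their product determine the traces of all words in them. So the absolutely irreducible representations $\theta$ and $\theta^\sigma$ are conjugate by a matrix $c_\sigma$, unique up to a scalar. It centralizes the transvection $\theta(\gamma_1)$, so there is a unique unipotent choice of $c_\sigma$. Then $\sigma\mapsto c_\sigma$ extends $\theta$ to $\pi_1(U)\to L$.

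Let $Y\to U$ be the associated $H$-torsor. The image of the decomposition group at $i\in\{0,1,\infty\}$ centralizes $\theta(\gamma_i)$, so in $H$ it equals the inertia group. Hence the boundary points are rational and $Y$ is good.
\end{proof}

At the places dividing $e$, the number of local representations grows with the local degree. The next lemma shows that, projectively, they nevertheless lie in finitely many one-parameter families.

\begin{lem}\label{models}
There are a number field $k\supset\mu_e$ and finitely many $H$-torsors $Y_i\to U_i$, over dense open subsets of $\PP^1_k$, such that
\begin{itemize}
\item every cyclic subgroup of $H$ is an inertia group of some $Y_i$;
\item if $F\supset k$ is a non-archimedean local field and $\varphi:\Gamma_F\to\GL_2(\F_p)$ has non-cyclic projective image contained in $H$, then its projectivization $\bar\varphi$ is a specialization of some $Y_i$.
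\end{itemize}
\end{lem}

\begin{proof}
Take $k=\Q(\mu_e)$. We define two finite families of Galois covers of the line. The $Y_i$ are the torsors induced from them along all embeddings of their groups in $H$.

First let $D\subset H$ have order prime to $p$. Its preimage $\tilde D$ in $\GL_2(\F_p)$ also has order prime to $p$. So the natural representation of $\tilde D$ lifts to a representation $\tilde D\to\GL_2(k)$, in which the same elements are scalar. This gives a faithful action of $D$ on $\PP^1_k$, and we take the cover $\PP^1_k\to D\bs\PP^1_k\simeq\PP^1_k$.

Next let $d$ divide $p-1$ and let $\iota:\mu_d\to\F_p^*$ be an injective homomorphism. Choose integers $n(\zeta)$ reducing to $\iota(\zeta)^{-1}$ and put
\[\Phi(z)=\prod_{\zeta\in\mu_d}(1+\zeta z)^{n(\zeta)}.\]
For $\eta\in\mu_d$ we have $\Phi(\eta z)\equiv\Phi(z)^{\iota(\eta)}$ modulo $p$-th powers. Hence $k(z,\Phi(z)^{1/p})$ is a Galois extension of $k(z^d)$ of degree $pd$, and we take the corresponding cover.

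A cyclic subgroup of $H$ has order prime to $p$ or equal to $p$. The first family with $D$ cyclic and the second with $d=1$ therefore give the first property.

Now let $\varphi$ be as in the statement, with projective image $D$. If $p\nmid|D|$, the twist of $\PP^1$ by $\bar\varphi$ is the projectivization of the twist of $F^2$ by $\varphi:\Gamma_F\to\tilde D$. It thus has infinitely many $F$-points, and $\bar\varphi$ is a specialization of the first cover.

Suppose that $p$ divides $|D|$. The group $D$ is solvable, and two distinct subgroups of order $p$ generate $\PSL_2(\F_p)$. So $D$ lies in a Borel subgroup, and $D=\F_p\rtimes C$ with $C\subset\F_p^*$ of order $d>1$. Let $F\subset F'\subset F''$ be the corresponding fields. We can write $F''=F'(a^{1/p})$, where $C=\mathrm{Gal}(F'/F)$ acts on the class of $a$ in $F'^*/F'^{*p}$ by a faithful character $\chi:C\to\F_p^*$. If the residue characteristic were not $p$, then $F'^*/F'^{*p}$ would be an extension of $\Z/p\Z$ by $\mu_p$, and $\chi$ would be trivial. So $F\supset\Q_p$.

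Lift $\chi$ to a character with values in $\mu_d\subset\Z_p^*$, and let $\mathfrak m$ be the maximal ideal of the ring of integers of $F'$. Since $\chi\neq1$ and $p\nmid d$, we may take $a$ in the $\Z_p$-module $1+\mathfrak m$, with $\sigma(a)=a^{\chi(\sigma)}$ for all $\sigma\in C$. Consider the power series
\[\Psi(z)=\prod_{\zeta\in\mu_d}(1+\zeta z)^{\zeta^{-1}}\in1+dz+z^2\Z_p[[z]].\]
As $d$ is a unit, $\Psi$ defines a $C$-equivariant bijection $\mathfrak m\to1+\mathfrak m$. It satisfies $\Psi(\eta z)=\Psi(z)^\eta$ for $\eta\in\mu_d$. Write $a=\Psi(z_0)$, with $z_0\neq0$. Then
\[\Psi(\sigma z_0)=a^{\chi(\sigma)}=\Psi(\chi(\sigma)z_0),\]
so $\sigma z_0=\chi(\sigma)z_0$. Hence $z_0^d\in F$ and $F'=F(z_0)$. Take for $\iota$ the reduction map $\mu_d\subset\Z_p^*\to\F_p^*$. Then $\Phi(z_0)\equiv a$ modulo $p$-th powers, so the fibre of the second cover at $z_0^d$ is $F''$. Thus $\bar\varphi$ is obtained from this fibre by an embedding of the Galois group in $H$.
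\end{proof}

We will glue these families into a single connected cover. To retain their fibres over all finite extensions at once, we use Hensel's lemma in the following form.

\begin{lem}\label{hensel}
Let $v$ be a finite place of a number field $k$. Let $B\subset\A^N_k$ be a closed subvariety, $z_1,\dots,z_r\in k[B]$, and $B'\to B$ an \'etale morphism of affine varieties with a section over the subscheme $z_1=\dots=z_r=0$. For every $c>0$ there is an $\varepsilon>0$ with the following property. For every finite extension $F/k_v$, every $x\in B(F)$ with $\|x\|_v\leq c$ and $\max_j|z_j(x)|_v\leq\varepsilon$ lifts to $B'(F)$.
\end{lem}

\begin{proof}
Present $k[B']$ as $k[B][y_1,\dots,y_l]/(f_1,\dots,f_l)$, with invertible Jacobian determinant $J$. The section lifts to some $y^0\in k[B]^l$. Modulo the $z_j$, the $f_i(y^0)$ vanish and $J(y^0)$ is invertible. At a point $x$ as in the statement, the coefficients of the $f_i$ and the coordinates of $y^0$ are bounded, and $|f_i(y^0)|_v=O(\varepsilon)$. For small $\varepsilon$, the number $|J(y^0)|_v$ is bounded below. None of these bounds depends on $F$, so Hensel's lemma applies for a suitable $\varepsilon$ independent of $F$.
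\end{proof}

\begin{pro}\label{universal}
There is a good $H$-cover $Y$ over a number field $K_H\supset\mu_e$ with the following property. For every number field $K\supset K_H$, every place $v$ of $K$ and every $\varphi:\Gamma_{K_v}\to\GL_2(\F_p)$ with projective image in $H$, the projectivization $\bar\varphi$ is a specialization of $Y$.
\end{pro}

\begin{proof}
Let $k$ and $Y_1,\dots,Y_r$ be as in Lemma \ref{models}. After enlarging $k$ and changing the coordinate $s$ on each line, we may assume that the boundary points of $Y_i$ are rational, that $\infty\in U_i$, and that the fibre of $Y_i$ at $\infty$ is trivial. Let $\Sigma_i\subset k$ be the complement of $U_i$. Throughout, $F$ denotes an arbitrary finite extension of the completion of $k$ at one of the finitely many places dividing $e$.

\paragraph*{Step 1: Locating the non-cyclic fibres}
Let $b\in\Sigma_i$, and let $C$ be the stabilizer of a boundary point $y$ above $b$. The map $C\bs Y_i^c\to\PP^1$ is \'etale at the image of $y$. By Lemma \ref{hensel}, every $s\in U_i(F)$ close enough to $b$ lifts to $C\bs Y_i$, so that the fibre at $s$ reduces to the cyclic group $C$. The same argument applies at $\infty$, with $C=1$. Hence there is a $\delta>0$, independent of $F$, such that every $s\in U_i(F)$ defining a homomorphism with non-cyclic image satisfies
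\begin{equation}\label{bounds}
|s|\leq\delta^{-1}\qquad\text{and}\qquad|s-b|\geq\delta\quad\text{for all }b\in\Sigma_i.
\end{equation}

\paragraph*{Step 2: Patching}
Let $\mathcal C\to\A^1_\tau$ be the blow-up of $\PP^1_t\times\A^1_\tau$ at the points $(t,\tau)=(i,0)$ for $1\leq i\leq r$. The $i$-th exceptional line has coordinate $s=(t-i)/\tau$, and meets the rest of the fibre $\mathcal C_0$ at $s=\infty$. Let $\mathcal D$ be the union of the sections $t=i+\tau b$, for all $i$ and $b\in\Sigma_i$. Near $\tau=0$ they are disjoint and lie in the smooth locus. We glue $Y_i$ on the $i$-th exceptional line to the trivial torsor on the remaining component. This gives an $H$-torsor on $\mathcal C_0\smallsetminus\mathcal D_0$.

By formal patching (cf.\ \cite{HS99}), any $H$-torsor on $\mathcal C_0\smallsetminus\mathcal D_0$ extends to $(\mathcal C\smallsetminus\mathcal D)_{k[[\tau]]}$. Indeed, it extends to an \'etale torsor on the stack of $|H|$-th roots of $\mathcal D_0$, which lifts uniquely to all infinitesimal thickenings. One then applies the existence theorem \cite[Appendix A]{AV02} to the proper root stack of $(\mathcal C,\mathcal D)$.

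By Artin approximation we obtain a connected affine curve $T$, \'etale over $\A^1_\tau$, a point $o\in T(k)$ above $0$, and an $H$-torsor $\mathcal Y$ on $(\mathcal C\smallsetminus\mathcal D)_T$ with the given fibre at $o$. We shrink $T$ so that $\tau$ vanishes only at $o$ and the sections are disjoint over $T$.

Let $P\in T(\bar k)$ be different from $o$. Then $\mathcal Y_P$ is a torsor over an open subset of $\PP^1$. By Abhyankar's lemma the conjugacy class of inertia is constant along each section, so every cyclic subgroup of $H$ is an inertia group of $\mathcal Y_P$. The stabilizer of a geometric component of $\mathcal Y_P$ therefore meets every conjugacy class, and so equals $H$. Thus $\mathcal Y_P$ is a good $H$-cover over any number field over which $P$ and the boundary points are rational.

\paragraph*{Step 3: Choice of the parameter}
Let $z_1,\dots,z_l$ be generators of $k[T]$ vanishing at $o$. In the chart $\A^1_s\times T$ of $\mathcal C_T$ given by $t=i+\tau s$, the complement $B_i$ of $\mathcal D$ is the affine variety on which
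\[\Delta_i=\prod_{b\in\Sigma_i}(s-b)\ \prod_{j\neq i}\ \prod_{b\in\Sigma_j}\bigl(i-j+\tau(s-b)\bigr)\]
is invertible. On $B_i$ we have the torsor $\mathcal Y$ and the pull-back of $Y_i$. Their scheme of isomorphisms is finite \'etale over $B_i$, and has a section over $z_1=\dots=z_l=0$. If $s$ satisfies \eqref{bounds} and the $|z_j(P)|$ are small, then the coordinates $s,z_1,\dots,z_l,\Delta_i^{-1}$ are uniformly bounded at $(s,P)$. Lemma \ref{hensel} then gives an $\varepsilon>0$, independent of $F$, such that:
\begin{itemize}
\item[($*$)] if $P\in T(F)\smallsetminus\{o\}$ has $\max_j|z_j(P)|\leq\varepsilon$ and $s\in F$ satisfies \eqref{bounds}, then the fibre of $\mathcal Y_P$ at $t=i+\tau(P)s$ is isomorphic to the fibre of $Y_i$ at $s$.
\end{itemize}

By Riemann--Roch there is a non-constant $u:T^c\to\PP^1_k$ whose only zero is $o$. Each $z_j$ satisfies a monic equation over the local ring $k[u]_{(u)}$ whose other coefficients vanish at $u=0$. Take a large integer $\nu$ and a point $P\in T(\bar k)$ with $u(P)=e^\nu$. Then $|z_j(P)|\leq\varepsilon$ for all $j$, at every place of $k(P)$ dividing $e$. Let $Y=\mathcal Y_P$, and let $K_H\supset k(P)$ be a number field over which $Y$ is good.

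Let $K$, $v$ and $\varphi$ be as in the statement. If $\bar\varphi$ has cyclic image, we apply Lemma \ref{cyclic}. Otherwise $v$ divides $e$, by Lemma \ref{groups}. By Lemma \ref{models} and Step 1, $\bar\varphi$ is the fibre of some $Y_i$ at a point satisfying \eqref{bounds}. We conclude by ($*$) with $F=K_v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K_{(p)}$ be a compositum of the fields $K_H$ for the two possible groups $H$. Let $h:E\to\PGL_2(\F_p)$ be the projectivization of $\rho$, and put $H=h(G)$. The group $h(E_0)$ centralizes $\PSL_2(\F_p)$, so it is trivial and $h(E)=H$. The group $G\cap\ker h$ is solvable, and conditions (a) and (b) hold by Lemma \ref{groups}. Also $e$ divides $|G|$, so $\mu_e\subset K$.

For (i), apply Corollary \ref{criterion} to the cover of Proposition \ref{universal}, of which every $h\circ s_{x_v}$ is a specialization. For (ii), use the cover of Lemma \ref{rigid} instead. All the $h\circ s_{x_v}$ have cyclic image, by hypothesis and by Lemma \ref{groups}, so they are specializations by Lemma \ref{cyclic}.
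\end{proof}

\begin{proof}[Proof of Theorem \ref{intro}]
The group $G$ is the product of the corresponding groups for the prime powers exactly dividing $N$. So it suffices to prove (BM), and the approximation statement in (ii), for $N=p^r$. If $p\leq3$, then $G$ is solvable and Theorem \ref{demeio} gives (BM). If $p\geq5$, reduction modulo $p$ shows that $X$ is of type $\GL_2(\F_p)$, and Theorem \ref{main}(i) gives (BM) over large fields.

Suppose that $N$ is prime and $\mu_{|G|}\subset K$. Each Sylow subgroup $Q$ of $G$ has a faithful representation of dimension $2$ over $K$. The quotient $Q\bs\A^2$ is rational, being birational to a $\mathbb G_m$-torsor over an open subset of $Q\bs\PP^1$. So $Q\bs\SL_n$ is stably rational. A class in $\Brnr X$ vanishing at the base point thus vanishes on $Q\bs\SL_n$, and is killed by $[G:Q]$. As this holds for all $Q$, we get $\Brnr X=\Br K$. This completes the proof of (i).

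For (ii), each $\varphi_v$ is tame and $\mu_{|G|}\subset K$, so $\varphi_v$ has abelian image $A_v$. It is defined by a point $x_v$ coming from the stably rational variety $A_v\bs\SL_n$. Every class in $\Brnr X$ therefore takes the same value at $x_v$ and at the base point. Taking the base point at all other places, we obtain a family orthogonal to $\Brnr X$. Theorem \ref{main}(ii) applies to it if $p\geq5$, and Theorem \ref{demeio} if $p\leq3$.
\end{proof}

\begin{rem}
The group $G=\PSL_2(\F_p)$ escapes this method because of its Klein subgroups. By \cite{KLN19}, for any fixed cover of the line there are infinitely many places at which no specialization has such a group as its image.
\end{rem}

\section{Weak approximation for stabilizers with arbitrary composition factors}\label{arbitrary}

For a general quotient $H$ we do not have condition (b). We can do without it when the local homomorphisms have abelian image, by choosing a cover for which $f$ has a section.

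\begin{thm}\label{general}
Let $G$ be a finite group and $R$ a solvable normal subgroup. There is a number field $K_0$ such that, over every number field $K\supset K_0$, a Grunwald problem $(\varphi_v)_{v\in S}$ for $G$ has a solution whenever each $\varphi_v$ has abelian image in $G$ and cyclic image in $G/R$.

In particular, if every abelian subgroup of $G$ has cyclic image in $G/R$, then every Grunwald problem at places not dividing $|G|$ has a solution over such a field.
\end{thm}

\begin{proof}
We may assume that $G\neq1$. Put $H=G/R$ and $X=G\bs\SL_n$.

\paragraph*{Step 1: Choice of the cover}
By the Riemann existence theorem there is a connected $G$-cover of the line over $\bar\Q$ with branch cycles $g,g^{-1}$ for all $g\neq1$. It descends to a good $G$-cover $Y_G\to U$ over a number field $K_0\supset\mu_{|G|^2}$. We work over $K\supset K_0$. Then $Y=R\bs Y_G$ is a good $H$-cover, and $W=G\bs(\SL_n\times Y)$ has property (BM) by Proposition \ref{fibration}.

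By Hilbert's Theorem 90 there is a $G$-equivariant rational map $Y_G\dashrightarrow\SL_n$. Together with the projection to $Y$ it gives an equivariant rational map $j:Y_G\dashrightarrow\SL_n\times Y$, which descends to a rational section of $f$. Unramified classes are constant along this section. So $\Brnr W=\Br K\oplus\mathcal B$, where $\mathcal B$ consists of the classes vanishing on it. The group $\mathcal B$ is finite, since $W^c$ is rationally connected by \cite{GHS03}.

\paragraph*{Step 2: Choice of the local points}
Let $v\in S$, let $A$ be the image of $\varphi_v$, and let $C$ be the image of $A$ in $H$. Choose a boundary point $y$ of $Y$ fixed by $C$, and let $z$ be its image in $C\bs Y^c$.

By Lemma \ref{abelian}, the pull-back of a class $\alpha\in\mathcal B$ to $A\bs(\SL_n\times Y)$ comes from a class $\alpha_A\in\Br(C\bs Y^c)$. Pulling back further by $j$, we see that $\alpha_A$ vanishes on $Y_G^c$. Since $z$ is the image of a $K$-point of $Y_G^c$, we get $\alpha_A(z)=0$. So all the $\alpha_A$ vanish on a $v$-adic neighbourhood of $z$.

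The twist of $\SL_n$ by $\varphi_v$ has a $K_v$-point. The twist of $Y^c$ has the point $y$, and hence has $K_v$-points above $U$ arbitrarily close to $y$. We obtain a $K_v$-point of $A\bs(\SL_n\times Y)$ whose image $w_v\in W(K_v)$ satisfies $\alpha(w_v)=0$ for all $\alpha\in\mathcal B$, and such that $q(w_v)$ defines $\varphi_v$.

\paragraph*{End of the proof}
For $v\notin S$, take $w_v$ on the section. Then $(w_v)$ is orthogonal to $\Brnr W$, so we can approximate it at the places of $S$ by a point $w\in W(K)$. The point $q(w)$ defines a homomorphism $\Gamma_K\to G$ with the required restrictions. For the last assertion, note that $\varphi_v$ has abelian image when $v\nmid|G|$, because $\mu_{|G|}\subset K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro2}]
Write the given group as $H=\mathcal F/\mathcal N$, with $\mathcal F$ free of finite rank, and put
\[G=\mathcal F/[\mathcal N,\mathcal N]\mathcal N^{|H|}.\]
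This is a finite extension of $H$ by an abelian group $R$. By Theorem \ref{general} it is enough to show that the abelian subgroups of $G$ have cyclic image in $H$.

If not, there are commuting elements $a,b\in G$ whose images form a basis of a subgroup $B\simeq(\Z/\ell\Z)^2$ of $H$, for some prime $\ell$. The preimage $\mathcal F_B$ of $B$ in $\mathcal F$ is free. So $\mathcal F_B\to B$ lifts to the Heisenberg group of order $\ell^3$. This lift sends $\mathcal N$ to the centre $\Z/\ell\Z$, and therefore factors through the preimage of $B$ in $G$. But in the Heisenberg group, lifts of a basis of $B$ never commute. This contradicts $ab=ba$.
\end{proof}

\end{document}
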